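\documentclass[a4paper,10pt]{article}
\usepackage[small]{titlesec}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\nn}{\mathbf n}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Id}{\mathbf 1}
\newcommand{\sYL}{\sigma_{\mathrm{YL}}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The Yang--Lee edge of the high-temperature Ising model\\ is not mean-field below six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that the Lee--Yang zeros of the nearest-neighbour Ising model on $\ZZ^d$, $2\le d\le5$, violate the mean-field square-root law at the Yang--Lee edge, in an explicit range of high temperatures. Along a sequence of scales, they exceed it by a power of a logarithm. Thus the upper critical dimension of the edge is at least six, the value predicted by Fisher. The proof combines an exact sum rule for random-current clusters in an imaginary field with a reflection estimate on their size. We also show that the susceptibility diverges at the edge at least at the mean-field rate, in every dimension and at every temperature above the critical one.
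\end{abstract}

\section{Statement and notation}\label{sec:statement}
Borgnia, Chung and Shapiro \cite{BCS} regard the Lee--Yang zeros of the Ising model as a spectrum, and the two-point function as its Green's function. They locate the bottom of this spectrum in the near-critical planar model: it is comparable to the mass gap raised to the power $15/8$. For a Schr\"odinger operator, the next question is how the density of states behaves there. For $-\Delta$ on $\ZZ^d$, it is of order $t^{d/2-1}$ at distance $t$ from the bottom. The density of Lee--Yang zeros is expected to be of order $t^{\sYL}$, where $\sYL$ is the \emph{Yang--Lee edge exponent}.

In one dimension, the calculation of Lee and Yang \cite{LY} gives $\sYL=-1/2$. In an imaginary field $\ii\theta$, the mean-field equation for the magnetization $\ii\mu$ is $\mu=\tan(\theta+2d\beta\mu)$. Its solution has a square-root branch point, which gives $\sYL=1/2$. Following the series analysis of Kortman and Griffiths \cite{KG}, Fisher \cite{Fis} identified the edge with the critical point of an $\ii\varphi^3$ theory. He predicted that the square-root law holds above six dimensions and fails below six. We prove the second half of this prediction at high temperature.

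Let $d\ge2$ and $0<\beta<\beta_c$. For a finite $\Lambda\subset\ZZ^d$ with nearest-neighbour edges $E(\Lambda)$, set
\begin{equation}\label{eq:partition}
 Z_\Lambda(\theta)=2^{-|\Lambda|}\sum_{\sigma\in\{-1,1\}^\Lambda}
 \exp\Big(\beta\sum_{uv\in E(\Lambda)}\sigma_u\sigma_v+\ii\theta\sum_{v\in\Lambda}\sigma_v\Big).
\end{equation}
The Lee--Yang theorem \cite{LY} states that $Z_\Lambda(\theta)$ is a constant multiple of $\prod_{j=1}^{|\Lambda|}\sin(\alpha_j-\theta)$, with real $\alpha_j\in(0,\pi)$ placed symmetrically about $\pi/2$. Let $\theta_L$ be the smallest $\alpha_j$ for the box $\Lambda_L=[-L,L]^d\cap\ZZ^d$. The \emph{Yang--Lee edge} is $\theta_c=\inf_L\theta_L$. It is positive for $\beta<\beta_c$ \cite[Theorem 1 and Corollary 1]{JN}. In the convention of \cite{BCS}, one has $\ii\theta=\beta h$ and $\theta_c=\beta\mathcal L_\beta$.

Since the pressure exists, the empirical distributions of the $\alpha_j$ in $\Lambda_L$ converge to a probability measure $\rho$ on $[\theta_c,\pi-\theta_c]$. Define the \emph{integrated density of zeros} and the \emph{susceptibility} by
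\begin{equation}\label{eq:def}
 N(t)=\rho([\theta_c,\theta_c+t]),\qquad
 \chi(\theta)=\int\frac{\dd\rho(\alpha)}{\sin^2(\alpha-\theta)}\qquad(0\le\theta<\theta_c).
\end{equation}
The square-root law says that $N(t)\asymp t^{3/2}$ and $\chi(\theta_c-\delta)\asymp\delta^{-1/2}$. We will see that $\chi(\theta)=\sum_xG_\theta(x)$, where $G_\theta(x)\ge0$ is the truncated correlation of $\sigma_0$ and $\sigma_x$. We put $\xi(\theta)^2=\chi(\theta)^{-1}\sum_x|x|^2G_\theta(x)$.

\begin{thm}\label{thm:main}
Let $2\le d\le5$ and suppose that $\theta_c>\pi/4$, as is the case for $\beta\le1/(14d)$. There is $a=a(d)>0$ such that
\begin{equation}\label{eq:main}
 \limsup_{t\downarrow0}\frac{N(t)}{t^{3/2}|\log t|^a}=\infty,
 \qquad
 \limsup_{\delta\downarrow0}\frac{\chi(\theta_c-\delta)}{\delta^{-1/2}|\log\delta|^a}=\infty.
\end{equation}
In particular, if $N(t)\asymp t^{1+\sYL}$, then $\sYL<1/2$. For $d=6$, under the same assumption on $\theta_c$, the second relation in \eqref{eq:main} holds with $\chi+\xi^2$ in place of $\chi$.
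\end{thm}

The non-strict comparison with mean-field theory needs no restriction on the dimension or the temperature.

\begin{thm}\label{thm:lower}
For every $d\ge2$ and $0<\beta<\beta_c$, there is $c>0$ such that
\begin{equation}\label{eq:lower}
 \chi(\theta_c-\delta)\ge c\,\delta^{-1/2}\qquad(0<\delta\le\theta_c).
\end{equation}
Consequently, $\limsup_{t\downarrow0}t^{-3/2}N(t)>0$.
\end{thm}

We do not prove that the exponent exists, or that the logarithm in \eqref{eq:main} can be replaced by a power. In six dimensions we show only that the mean-field laws $\chi\asymp\delta^{-1/2}$ and $\xi\asymp\delta^{-1/4}$ cannot both hold.

\paragraph{Where does six come from?}
Inside the Lee--Yang gap, $G_\theta$ is a sum of positive weights of clusters. Deleting a cluster $U$ lowers the imaginary magnetization at $z$ by an amount $H_U(z)\ge0$. The sum rule of Lemma~\ref{lem:sum} bounds the mean of $\sum_zH_U(z)^2$ by $\chi$. Under the square-root law, a typical cluster resembles a walk of $\chi$ steps. A stretch of $m$ steps and diameter $r$ contributes a total of order $m^2$ to $H_U$ within a volume $r^d$, hence at least $m^4/r^d$ to the sum of squares. There are $\chi/m$ such stretches, and different dyadic values of $m$ contribute separately. The sum rule therefore requires
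\[
 \sum_{m\ \mathrm{dyadic}}\frac{m^3}{r(m)^d}<\infty.
\]
For $r(m)=m^{1/2}$, this means $d>6$. The clusters are not known to be diffusive, and the trivial bound $r(m)\le m$ gives nothing for $d=4,5$. We show by reflection that, for $d\le5$, the square-root law itself forces $r(m)\le Cm^{3/d}$. This is enough for the sum to diverge.

\paragraph{What about lower temperatures?}
The assumption $\theta_c>\pi/4$ means that the zeros in the fugacity $e^{2\ii\theta}$ stay in a closed arc of the open left half-plane. It makes different parts of a cluster repel each other at all distances (Lemma~\ref{lem:repulsion}). At small $\theta$ they attract at short distances, and our path expansion does not apply. The exponent is expected to be the same for all $0<\beta<\beta_c$ \cite{Fis,KF}.

\bigskip

Section~\ref{sec:prelim} recalls the cluster representation. Section~\ref{sec:sum} proves the sum rule and deduces Theorem~\ref{thm:lower}. Section~\ref{sec:paths} encodes clusters as walks with submultiplicative weights. Section~\ref{sec:size} bounds the size of these walks, and Section~\ref{sec:log} adds the contributions of the different scales. The explicit temperature range is verified in Appendix~\ref{sec:range}.

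Conformal field theory predicts $\sYL=-1/6$ for $d=2$ \cite{Car}, and series expansions give approximately $0.08$, $0.26$ and $0.40$ for $d=3,4,5$ \cite{BP}. Brydges and Imbrie \cite{BI} relate the analogous singularity of a continuum hard-core gas to branched polymers in two more dimensions. We know of no published proof that the square-root law fails for the Ising model in four or five dimensions.

Our starting point is the work of Camia, Jiang and Newman. Their erratum \cite{CJNe}, written in response to \cite[Appendix A]{BCS}, proves the Ursell-function monotonicity of \cite{CJN} through the cluster formula \eqref{eq:cluster}. The derivative formulas \eqref{eq:dw} and \eqref{eq:dJ} are implicit there. The cluster formula is an Ising counterpart of the Christoffel--Darboux identity of Heilmann and Lieb \cite{HL}. The threshold $\pi/4$ also appears in Watanabe's comparison of first zeros under coverings \cite[Theorem B]{Wat}. Theorem~\ref{thm:lower} follows the tree-graph method of Aizenman and Newman \cite{AN}. Gaining a logarithm from many scales goes back to Lawler's work on intersections of random walks \cite{Law} and, for the Ising model, to Aizenman and Duminil-Copin \cite{ADC}.

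Throughout, $|x|$ is the supremum norm, $\sigma_e=\sigma_u\sigma_v$ for an edge $e=uv$, and $\|\cdot\|_p$ is the $\ell^p$ norm over sites. The positive constants $c,C$ depend only on $d$ and $\beta$, and vary from line to line.

\section{Preliminaries}\label{sec:prelim}
We allow couplings $J_e\in[0,\beta]$ and site-dependent fields $\theta_v$ in \eqref{eq:partition}, and write $\av\cdot$ for the resulting complex expectation. Unless stated otherwise, formulas are evaluated at $\theta_v\equiv\theta\ge0$. With $\partial_x=\partial/\partial\theta_x$, put
\[
 F=-\log\frac{Z_\Lambda}{Z_\Lambda(0)},\qquad
 \mu^\Lambda_x=\partial_xF=-\ii\av{\sigma_x},\qquad
 G^\Lambda(x,y)=\partial_x\partial_yF=\av{\sigma_x\sigma_y}+\mu^\Lambda_x\mu^\Lambda_y,
\]
and set $\mu_x^\Lambda=0$ for $x\notin\Lambda$.

The monotonicity theorem \cite[Theorem 1 and Remark 1]{CJNe} states that the zero-field Ursell functions of a finite ferromagnet satisfy $(-1)^{k-1}u_{2k}\ge0$ and $(-1)^{k-1}\partial_{J_e}u_{2k}\ge0$, with repeated sites allowed. In our notation, \emph{the Taylor coefficients of $F$ in the variables $\theta_v$ are nonnegative and nondecreasing in each $J_e$}. For $\Lambda\subset\Lambda_L$ and $\theta<\theta_L$, this series is dominated by the convergent series of the full box. Hence
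\begin{equation}\label{eq:positive}
 Z_\Lambda>0\quad\text{for all real fields with }\max_v|\theta_v|\le\theta.
\end{equation}
In the same range, $\mu_x^\Lambda$ and $G^\Lambda(x,y)$ are nonnegative and nondecreasing in $\theta$, $J$ and $\Lambda$. In particular, $\mu_x^\Lambda\ge\tan\theta$ for $x\in\Lambda$.

For $J\equiv\beta$ and $\theta<\theta_c$, denote their increasing limits as $\Lambda\uparrow\ZZ^d$ by $\mu=\mu(\theta)$ and $G(y-x)=G_\theta(y-x)$. The spatial averages over $\Lambda_L$ have the same limits, so the Lee--Yang product gives
\[
 \mu(\theta)=\int\cot(\alpha-\theta)\,\dd\rho(\alpha),\qquad
 \chi=\mu'=\sum_xG(x).
\]
These are power series with nonnegative coefficients. Thus $\chi$ is increasing and convex, and $\chi\ge1$.

A \emph{cluster} $\nn:x\to y$ is a finite connected subgraph, with vertex set $U=U(\nn)\ni x,y$ and multiplicities $\nn_e\in\{1,2\}$ on its edges, whose set of odd-degree vertices is $\{x\}\mathbin\triangle\{y\}$. Degrees count multiplicity. For clusters in $\Lambda$, define
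\[
 \omega(\nn)=\prod_{\nn_e=1}\sinh2J_e\prod_{\nn_e=2}(\cosh2J_e-1),\qquad
 g(U)=\frac{Z_{\Lambda\setminus U}}{Z_\Lambda},\qquad
 w(\nn)=2^{1-|U|}\omega(\nn)g(U)^2.
\]
A \emph{mirror} is a hyperplane $\{z_i=k\}$ or $\{z_i-z_j=k\}$ with $k\in\ZZ$. We write $\HH$ for the sites strictly on one side of it, and $\bar x$ for the reflection of $x$. The first identity below is \cite[Lemma 1]{CJNe}. The last is its version for folded currents, in the spirit of \cite{MM,ADTW}.

\begin{lem}\label{lem:cluster}
For $x,y\in\Lambda$ and any fields with $Z_\Lambda\ne0$,
\begin{equation}\label{eq:cluster}
 G^\Lambda(x,y)=\sum_{\nn:x\to y}w(\nn).
\end{equation}
Let $\sigma,\tau$ be independent copies, and put $p=(\sigma+\tau)/2$, $q=(\sigma-\tau)/2$. In the range \eqref{eq:positive}, every function $f$ satisfies
\begin{equation}\label{eq:cluster-f}
 2\av{q_xq_yf(p)}_\Lambda=\sum_{\nn:x\to y}w(\nn)\av{f(p)}_{\Lambda\setminus U},
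\end{equation}
where $p=0$ on $U$ on the right. If moreover $J\equiv\beta$, $\theta_v\equiv\theta$, $\Lambda=\bar\Lambda$ and $x,y\in\HH$, then
\begin{equation}\label{eq:folded}
 G^\Lambda(x,y)-G^\Lambda(x,\bar y)=\sum_{\nn:x\to y}w^-(\nn),\qquad
 w^-(\nn)=\Id_{\{U\subset\HH\}}2^{1-|U|}\omega(\nn)g(U\cup\bar U).
\end{equation}
\end{lem}
\begin{proof}
The Gibbs exponent of the two copies is $2\sum_{uv}J_{uv}(p_up_v+q_uq_v)+2\ii\sum_v\theta_vp_v$. At each site, exactly one of $p_v,q_v$ is nonzero. Expand
\[
 e^{2Jq_uq_v}=1+\sinh(2J)\,q_uq_v+(\cosh2J-1)\,q_u^2q_v^2,
\]
and group the terms by the component $\nn$ of $x$ among the edges carrying a nonconstant factor. Every site of $U$ carries a positive power of $q$. Hence $p=0$ on $U$, and $U$ decouples from its complement. The sum over $q\in\{-1,1\}^U$ equals $2^{|U|}$ if $\nn$ is a cluster from $x$ to $y$, and vanishes otherwise. The normalization in \eqref{eq:partition} supplies $4^{-|U|}$, and the remaining terms sum to the two-copy model on $\Lambda\setminus U$. This proves \eqref{eq:cluster-f}. The case $f=1$ gives \eqref{eq:cluster}, since $2\av{q_xq_y}=G^\Lambda(x,y)$.

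For \eqref{eq:folded}, use a single copy and put $\tau_v=\sigma_{\bar v}$ for $v\in\HH$. By symmetry, the left side is $2\av{q_xq_y}$. No edge joins $\HH$ to $\bar\HH$, and spins on the mirror interact with $\HH\cup\bar\HH$ only through $p$. The same expansion applies, and now the remaining terms sum to $Z_{\Lambda\setminus(U\cup\bar U)}$.
\end{proof}

It follows that the inequalities of Messager and Miracle-Sol\'e \cite{MM} for these mirrors hold throughout the gap.

\begin{lem}\label{lem:mms}
For $0\le\theta<\theta_c$ and $i\ne j$,
\begin{equation}\label{eq:mms}
 G(x+2e_i)\le G(x)\quad(x_i\ge0),\qquad G(x+e_i-e_j)\le G(x)\quad(x_i\ge x_j).
\end{equation}
Consequently, $G(x)\le C\chi\,(1+|x|)^{-d}$.
\end{lem}
\begin{proof}
By \eqref{eq:positive}, the right side of \eqref{eq:folded} is nonnegative. The mirrors $\{z_i=x_i+1\}$ and $\{z_i-z_j=x_i-x_j+1\}$ give \eqref{eq:mms}.

For the last claim, we may assume that $x_1=|x|\ge2d$ and that all coordinates are nonnegative. The first inequality lowers $x_2,\dots,x_d$ to $0$ or $1$ without decreasing $G$. Replace each $1$ by $-1$, and use the second inequality to remove it at the price of one unit of $x_1$. Thus $G(x)\le G(ne_1)$ for some $n\ge|x|-d$. On the other hand, moving all units of a point $y$ to its largest coordinate gives $G(y)\ge G(|y|_1e_1)$. Hence $G(y)\ge G(x)$ whenever $n-|y|_1$ is even and nonnegative. There are at least $c|x|^d$ such points.
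\end{proof}

\section{A sum rule and the lower bound}\label{sec:sum}
For $U\subset\Lambda$, put $H_U(z)=\mu_z^\Lambda-\mu_z^{\Lambda\setminus U}$. By the monotonicity theorem, this is a power series in $\theta$ with nonnegative coefficients. The definition of $w$ gives
\begin{equation}\label{eq:dw}
 \partial_zw(\nn)=2H_U(z)\,w(\nn).
\end{equation}
The first moment of $H_U(z)$ is therefore a three-point function. Its second moment factorizes exactly.

\begin{lem}[Sum rule]\label{lem:sum}
In the range \eqref{eq:positive}, for all $x,y,z\in\Lambda$,
\begin{equation}\label{eq:sum}
 \sum_{\nn:x\to y}w(\nn)\big(H_U(z)^2+\Id_U(z)\big)=G^\Lambda(x,z)\,G^\Lambda(z,y).
\end{equation}
\end{lem}
\begin{proof}
Multiplying \eqref{eq:cluster} by $Z_\Lambda^2$ gives an identity between entire functions of the fields:
\begin{equation}\label{eq:entire}
 \partial_xZ_\Lambda\,\partial_yZ_\Lambda-Z_\Lambda\,\partial_x\partial_yZ_\Lambda
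 =\sum_{\nn:x\to y}2^{1-|U|}\omega(\nn)Z_{\Lambda\setminus U}^2.
\end{equation}
We evaluate it at a zero of the partition function. Adding $s$ to $\theta_z$ turns $Z_\Lambda$ into $Z_\Lambda(\cos s-\mu_z^\Lambda\sin s)$, which vanishes when $\cot s=\mu_z^\Lambda$. For this fixed $s$, its derivative in $\theta_x$ is $-Z_\Lambda G^\Lambda(x,z)\sin s$. The left side of \eqref{eq:entire} thus becomes $Z_\Lambda^2G^\Lambda(x,z)G^\Lambda(z,y)\sin^2s$.

If $z\notin U$, the shift multiplies $Z_{\Lambda\setminus U}^2$ by $(\cos s-\mu_z^{\Lambda\setminus U}\sin s)^2=H_U(z)^2\sin^2s$. If $z\in U$, the factor is $1=(H_U(z)^2+1)\sin^2s$, because $H_U(z)=\cot s$. Dividing by $Z_\Lambda^2\sin^2s$ proves \eqref{eq:sum}.
\end{proof}

By \eqref{eq:dw}, \eqref{eq:sum} and two applications of Cauchy--Schwarz, for $\theta<\theta_c$,
\[
 \partial_\theta G^\Lambda(x,y)\le2\sum_z\big(G^\Lambda(x,y)G^\Lambda(x,z)G^\Lambda(z,y)\big)^{1/2}\le2\chi\,G^\Lambda(x,y)^{1/2}.
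\]
Integrating and letting $\Lambda\uparrow\ZZ^d$, we obtain
\begin{equation}\label{eq:sqrt}
 G_\theta(x)^{1/2}\le G_{\theta'}(x)^{1/2}+\mu(\theta)-\mu(\theta')\qquad(0\le\theta'\le\theta<\theta_c).
\end{equation}

We next express $H$ itself through clusters. We have $\partial_{J_{uv}}\mu_z^\Lambda=\partial_z\big(\mu_u^\Lambda\mu_v^\Lambda-G^\Lambda(u,v)\big)$. Writing $\partial_zG^\Lambda(u,v)=\frac12\partial_vG^\Lambda(u,z)+\frac12\partial_uG^\Lambda(v,z)$ and using \eqref{eq:dw} gives
\begin{equation}\label{eq:dJ}
 \partial_{J_{uv}}\mu_z^\Lambda=\sum_{\nn:u\to z}w(\nn)\mu_v^{\Lambda\setminus U}+\sum_{\nn:v\to z}w(\nn)\mu_u^{\Lambda\setminus U}.
\end{equation}
Now take $J\equiv\beta$ and $S\subset\Lambda$. Let a superscript $t$ indicate that the couplings of the edges meeting $S$ have been lowered to $t$. Integrating \eqref{eq:dJ} yields
\begin{equation}\label{eq:H}
 H_S(z)=\Id_S(z)\tan\theta+\int_0^\beta\sum_{(u,v)}\ \sum_{\nn:u\to z}w^t(\nn)\,\mu_v^{t,\Lambda\setminus U}\,\dd t,
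\end{equation}
where $(u,v)$ runs over the oriented edges meeting $S$. There are at most $4d|S|$ of them. By monotonicity, the inner sum is at most $G^\Lambda(u,z)\mu_v^\Lambda$.

\paragraph{Infinite volume.}
Fix $\theta<\theta_c$ and couplings in $[0,\beta]$ on $\ZZ^d$. If $\av\cdot_s$ is the expectation with the couplings meeting $S$ multiplied by $s$, then
\begin{equation}\label{eq:g}
 \log g(S)=-|S|\log\cos\theta-\int_0^1\sum_{e\cap S\ne\varnothing}J_e\av{\sigma_e}_s\,\dd s.
\end{equation}
Since $\av{\sigma_u\sigma_v}=G^\Lambda(u,v)-\mu_u^\Lambda\mu_v^\Lambda$, this converges as $\Lambda\uparrow\ZZ^d$. So does each $w(\nn)$. By \eqref{eq:sum}, the clusters starting at a given site with $|U|>k$ have total weight at most $\chi^2/k$, uniformly in $\Lambda$ and $J$. Hence \eqref{eq:cluster} and \eqref{eq:H} pass to the limit. The norm $\|H_S\|_1$ converges by domination, so $w(\nn)$ is its value at $\theta=0$ multiplied by $\exp(2\int_0^\theta\|H_U\|_1)$. This is a power series with nonnegative coefficients, and sums of such weights may be differentiated term by term.

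For $J\equiv\beta$, the limiting weights are translation invariant. Let $\EE$ be the expectation over clusters starting at $0$, with arbitrary endpoint and probabilities $w(\nn)/\chi$. Sum \eqref{eq:sum} over $y,z$ and use Fatou's lemma. Together with \eqref{eq:dw} and \eqref{eq:H}, this gives
\begin{equation}\label{eq:moments}
 \EE\big[\|H_U\|_2^2+|U|\big]\le\chi,\qquad
 \EE\|H_U\|_1=\frac{\chi'}{2\chi},\qquad
 \|H_U\|_1\le C\mu\chi|U|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $H_U=\mu$ on $U$, the first bound in \eqref{eq:moments} gives $(1+\mu^2)\EE|U|\le\chi$. The other two then give the tree-graph inequality
\begin{equation}\label{eq:tree}
 \chi'\le C\chi^3.
\end{equation}
Thus $\chi^{-2}$ is Lipschitz, and \eqref{eq:lower} follows once we know that $\chi$ diverges at $\theta_c$.

For this, let $\chi_L=\max_x\sum_yG^{\Lambda_L}(x,y)$ for $\theta<\theta_L$. By the Lee--Yang product, $\chi_L$ diverges at $\theta_L$. In the box, $(\mu_v^{\Lambda_L})^2\le G^{\Lambda_L}(v,v)\le\chi_L$, so \eqref{eq:H} gives $\|H_U\|_1\le C\chi_L^{3/2}|U|$. By \eqref{eq:dw} and \eqref{eq:sum}, $\chi_L'\le C\chi_L^{7/2}$ almost everywhere. Hence $\chi(\theta)\ge\chi_L(\theta)\ge c(\theta_L-\theta)^{-2/5}$ for $\theta<\theta_c$. Taking the supremum over $L$ proves the divergence.

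Finally, integration by parts in \eqref{eq:def} gives
\begin{equation}\label{eq:tauber}
 \chi(\theta_c-\delta)\le C+C\int_0^\pi\frac{N(t)}{(t+\delta)^3}\,\dd t.
\end{equation}
If $N(t)=o(t^{3/2})$, the right side is $o(\delta^{-1/2})$, contrary to \eqref{eq:lower}.
\end{proof}

\section{A path expansion}\label{sec:paths}
In this section $\pi/4\le\theta<\theta_c$, so that $\mu_v^\Lambda\ge1$ for all $v\in\Lambda$. The signs in the two Griffiths inequalities for edges are then reversed.

\begin{lem}\label{lem:repulsion}
For all finite $\Lambda$, couplings in $[0,\beta]$, distinct sites $u,v$ and edges $e,f$,
\begin{equation}\label{eq:repulsion}
 \av{\sigma_u\sigma_v}\le0,\qquad
 0\le\av{\sigma_e}\av{\sigma_f}-\av{\sigma_e\sigma_f}\le\mu^2\sum_{x\in e,\,y\in f}G(y-x).
\end{equation}
\end{lem}
\begin{proof}
We have $\sigma_ue^{\ii\theta\sigma_u}=\ii e^{\ii(\theta-\pi/2)\sigma_u}$. Thus $-Z_\Lambda\av{\sigma_u\sigma_v}$ is the partition function with field $\theta-\pi/2$ at $u$ and $v$. It is positive by \eqref{eq:positive}, because $|\theta-\pi/2|\le\theta$.

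For two copies, $\sigma_u\sigma_v-\tau_u\tau_v=2(q_up_v+p_uq_v)$. Write $x'$ for the other endpoint of $e$, and $y'$ for that of $f$. By \eqref{eq:cluster-f},
\[
 \av{\sigma_e\sigma_f}-\av{\sigma_e}\av{\sigma_f}
 =\sum_{x\in e,\,y\in f}2\av{q_xq_yp_{x'}p_{y'}}
 =\sum_{x\in e,\,y\in f}\ \sum_{\nn:x\to y}w(\nn)\av{p_{x'}p_{y'}}_{\Lambda\setminus U}.
\]
The last factor vanishes if $x'$ or $y'$ lies in $U$. Otherwise it equals $\frac12\big(\av{\sigma_{x'}\sigma_{y'}}_{\Lambda\setminus U}-\mu_{x'}^{\Lambda\setminus U}\mu_{y'}^{\Lambda\setminus U}\big)$, which is at least $-\mu^2$. It is nonpositive by the first inequality if $x'\ne y'$, and because $\mu_{x'}^{\Lambda\setminus U}\ge1$ if $x'=y'$.
\end{proof}

Thus $\log Z_\Lambda$ has nonpositive first and second derivatives in the couplings. By \eqref{eq:g}, $g(S)$ is nondecreasing in each coupling, and $g(S\cup\{x\})\ge g(S)/\cos\theta\ge\sqrt2\,g(S)$ for $x\notin S$. Also, $\log Z_\Lambda$ is an increasing submodular function of the set of deleted edges. Hence, for distinct $x,y\notin S$,
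\[
 \iota(x,y;S):=\log\frac{g(S\cup\{x\})\,g(S\cup\{y\})}{g(S)\,g(S\cup\{x,y\})}\ge0.
\]
If $x$ and $y$ are not neighbours, we may integrate \eqref{eq:repulsion} separately over the couplings at $x$ and at $y$. This gives
\begin{equation}\label{eq:iota}
 \iota(x,y;S)\le C\mu^2\max_{|z-(y-x)|\le2}G(z).
\end{equation}
The function $\Psi(S)=2^{-|S|}g(S)^2$ is therefore increasing, has a submodular logarithm, and equals one on the empty set. Consequently,
\begin{equation}\label{eq:psi}
 \Psi(S\cup T)\le\Psi(S)\Psi(T).
\end{equation}
In these terms, $w=2\omega\Psi(U)$ and $w^-=2\omega\Psi(U\cup\bar U)^{1/2}\Id_{\{U\subset\HH\}}$. In particular $w^-\le w$, so \eqref{eq:folded} also passes to infinite volume. We work in infinite volume from now on.

Every cluster $\nn:x\to y$ has an Euler trail, that is, a walk from $x$ to $y$ crossing each edge $e$ exactly $\nn_e$ times. Order the $2d$ unit steps, and identify $\nn$ with its lexicographically first trail. Call the resulting walks \emph{admissible}, and give all other walks weight zero. We write $|\gamma|$ for the number of steps of $\gamma$, and $X(\gamma)$ for its displacement. An admissible walk satisfies $|U|-1\le|\gamma|\le2d|U|$.

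\begin{lem}\label{lem:submult}
For every concatenation of walks,
\begin{equation}\label{eq:submult}
 w(\gamma\circ\eta)\le w(\gamma)w(\eta),\qquad
 w^-(\gamma\circ\eta)\le w^-(\gamma)w^-(\eta).
\end{equation}
The first inequality holds for all couplings in $[0,\beta]$, and $w$ is nondecreasing in each coupling.
\end{lem}
\begin{proof}
A segment of an admissible walk is admissible, since a smaller trail of the segment could be substituted into the whole walk. If an edge is crossed once by $\gamma$ and once by $\eta$, use $\cosh2J-1\le\sinh^22J$. This shows that $\omega$ is submultiplicative, and \eqref{eq:psi} gives \eqref{eq:submult}. Both $\omega$ and $g$ are nondecreasing in the couplings.
\end{proof}

\section{The size of a cluster}\label{sec:size}
Let $2\le d\le6$ and $\theta_c>\pi/4$. Suppose that, for some $A\ge1$ and $0<\delta_0\le\theta_c-\pi/4$,
\begin{equation}\label{eq:hyp}
 \chi(\theta_c-\delta)\le A\delta^{-1/2}\qquad(\delta_0\le\delta\le\theta_c).
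\end{equation}
If $d=6$, suppose that $\xi^2$ obeys the same bound. Theorem~\ref{thm:main} will follow from a bound on the range of scales over which this is possible.

\begin{prop}\label{prop:range}
There is $K=K(d)$ such that these assumptions imply $\log(1/\delta_0)\le CA^K$.
\end{prop}

In the proof, $f\lesssim f'$ means $f\le CA^Kf'$ for some $K$ depending only on $d$. Multiplying $A$ by a constant, we may assume that $A^{-4}\le\theta_c-\pi/4$. Integrating \eqref{eq:hyp} gives
\begin{equation}\label{eq:mu}
 \mu(\theta_c-\delta)\le CA,\qquad
 \mu(\theta_c-\delta)-\mu(\theta_c-\delta')\le2A\sqrt{\delta'}\qquad(\delta_0\le\delta\le\delta'\le\theta_c).
\end{equation}

\begin{lem}\label{lem:decay}
For $\theta\le\theta_c-\delta_0$, we have $G_\theta(x)\lesssim(1+|x|)^{-2d/3}$.
\end{lem}
\begin{proof}
Put $\delta'=\theta_c(1+|x|)^{-2d/3}$ and $\theta'=\min(\theta,\theta_c-\delta')$. By Lemma~\ref{lem:mms} and \eqref{eq:hyp},
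\[
 G_{\theta'}(x)\le CA\,\delta'^{-1/2}(1+|x|)^{-d}\lesssim\delta'.
\]
By \eqref{eq:mu}, $\mu(\theta)-\mu(\theta')\lesssim\sqrt{\delta'}$. Now apply \eqref{eq:sqrt}.
\end{proof}

The next estimate is modelled on the inequality of Duminil-Copin and Panis \cite[Theorem 1.2]{DP}. For the critical zero-field model, they bound from below a sum of terms $(\av{\sigma_0\sigma_x}-\av{\sigma_0\sigma_{\bar x}})\av{\sigma_y\sigma_{\bar y}}$ over neighbours $x,y$, and deduce that the bubble diagram diverges for $d=3,4$. Here a walk interacts with its mirror image at a distance, which leads to a diagram with three lines.

\begin{lem}\label{lem:tail}
Let $d\le5$ and $\pi/4\le\theta\le\theta_c-\delta_0$. For $r\ge1$,
\begin{equation}\label{eq:tail}
 \sum_{|x|\ge r}G_\theta(x)\lesssim\chi(\theta)^2r^{-d/3}.
\end{equation}
\end{lem}
\begin{proof}
Take the mirror $\{z_1=R\}$ with $R\ge1$, and let $\HH=\{z_1<R\}$. Write $k(v)=R-v_1$ for the depth of $v$, and put $G^-(u,v)=G(v-u)-G(\bar v-u)$. We first prove that
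\begin{equation}\label{eq:flux}
 \sum_{x_1\ge R}G(x)\lesssim\chi\Big(R^{-2d/3}+\sum_{u,v\in\HH}\frac{G^-(0,u)\,G^-(u,v)}{(k(u)+k(v))^{2d/3}}\Big).
\end{equation}
Summing \eqref{eq:folded} over $y\in\HH$ and subtracting from $\chi$ bounds the left side by $\sum_\gamma(w(\gamma)-w^-(\gamma))$, where the walks start at $0$. For an admissible $\gamma$, let $b_i=w^-(\gamma[0,i])/w(\gamma[0,i])$ and $b_{-1}=1$. Then
\[
 w(\gamma)-w^-(\gamma)=w(\gamma)\sum_{i=0}^{|\gamma|}(b_{i-1}-b_i).
\]
Once the walk meets the mirror, $b_i=0$. Before that, list the vertex set $U$ of $\gamma[0,i]$ as $u_1,\dots,u_n$, in the order of first visits. Telescoping gives
\[
 b_i=\frac{g(U\cup\bar U)}{g(U)g(\bar U)}
 =\exp\Big(-\sum_{j,l\le n}\iota\big(u_j,\bar u_l;\{u_1,\dots,u_{j-1},\bar u_1,\dots,\bar u_{l-1}\}\big)\Big).
\]
The summands are nonnegative and do not depend on $i$. By \eqref{eq:iota}, \eqref{eq:mu} and Lemma~\ref{lem:decay}, each is $\lesssim(k(u_j)+k(u_l))^{-2d/3}$. Hence $1-b_0\lesssim R^{-2d/3}$. For $i\ge1$, if $\gamma[0,i-1]$ stays in $\HH$ and ends at $v$,
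\[
 0\le b_{i-1}-b_i\lesssim b_{i-1}\sum_{u\in\gamma[0,i-1]}(k(u)+k(v))^{-2d/3}.
\]
This also holds when step $i$ lands on the mirror: then $k(v)=1$, and the term $u=v$ is of order one.

Use \eqref{eq:submult} to cut $\gamma$ at times $i-1$ and $i$. The last piece sums to $\chi$, and the single step sums to at most $2d\,G(e_1)\lesssim1$. The first piece, multiplied by $b_{i-1}$, has weight $w^-(\gamma[0,i-1])$. Cutting it again at its first visit to $u$ bounds its sum by $G^-(0,u)G^-(u,v)$. This proves \eqref{eq:flux}.

We now sum over $v$. Let $\Gamma(j)=\sum_{x_1=j}G(x)$. For $u$ of depth $k$, the sum of $G^-(u,v)$ over all $v$ of depth $l$ is $\Gamma(k-l)-\Gamma(k+l)$. Suppose that $k,l\le L$, and put $j=|k-l|$. The first inequality in \eqref{eq:mms} gives $\Gamma(k+l)\ge\Gamma(j+2L)$. For points with $x_1=j+2L$ and $|x_2|\ge3L$, the second allows us to move $2L$ units from $x_1$ to $|x_2|$. Therefore
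\[
 \Gamma(k+l)\ge\sum_{x_1=j,\ |x_2|\ge5L}G(x).
\]
Summing over $l$ and using Lemma~\ref{lem:decay}, we obtain
\[
 \sum_{v:\,k(v)\le L}G^-(u,v)\le\sum_{|x_1|,|x_2|\le5L}G(x)
 \lesssim L^{d/3}+L^2\sum_{n\ge L}n^{d-3-2d/3}\lesssim L^{d/3}.
\]
The series converges because $d<6$. Taking $L=k(u),2k(u),4k(u),\dots$ gives
\[
 \sum_{v\in\HH}G^-(u,v)(k(u)+k(v))^{-2d/3}\lesssim k(u)^{-d/3}.
\]
The double sum in \eqref{eq:flux} is thus
\[
 \lesssim\sum_{k\ge1}k^{-d/3}\big(\Gamma(R-k)-\Gamma(R+k)\big).
\]

Let $r$ be an integer, and average over $r\le R<2r$. The terms with $k>r/2$ contribute at most $C\chi r^{-d/3}$. For the others, note that $\Gamma(j)\le2\chi/j$ for $j\ge1$, by \eqref{eq:mms}. Since the differences are nonnegative,
\[
 \frac1r\sum_{r\le R<2r}\big(\Gamma(R-k)-\Gamma(R+k)\big)\le\frac1r\sum_{j=r-k}^{r+k-1}\Gamma(j)\le\frac{Ck\chi}{r^2}\qquad(k\le r/2).
\]
These terms contribute at most $C\chi r^{-2}\sum_{k\le r}k^{1-d/3}\le C\chi r^{-d/3}$, again because $d<6$. Hence $\sum_{x_1\ge2r}G(x)\lesssim\chi^2r^{-d/3}$. Lattice symmetry and $\chi\ge1$ give \eqref{eq:tail}.
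\end{proof}

From now on, $\theta=\theta_c-\delta_0$. Short walks have comparable weights at smaller fields, so the preceding estimate applies to them at their own scale.

\begin{lem}\label{lem:short}
For $d\le6$ and $m,r\ge1$, the walks starting at $0$ satisfy
\begin{equation}\label{eq:short}
 \sum_{|\gamma|\le m}w(\gamma)\lesssim m,\qquad
 \sum_{|\gamma|\le m,\ |X(\gamma)|\ge r}w(\gamma)\lesssim m^2r^{-d/3}.
\end{equation}
\end{lem}
\begin{proof}
Let $\delta'=\max(\delta_0,A^{-4}m^{-2})$ and $\theta'=\theta_c-\delta'\ge\pi/4$. For admissible $\gamma$ with $|\gamma|\le m$, \eqref{eq:dw}, \eqref{eq:moments} and \eqref{eq:mu} give
\[
 \log\frac{w_\theta(\gamma)}{w_{\theta'}(\gamma)}\le Cm\,\mu(\theta)\big(\mu(\theta)-\mu(\theta')\big)\le C.
\]
The first sum is therefore at most $C\chi(\theta')\lesssim m$. The second is at most $C\sum_{|x|\ge r}G_{\theta'}(x)$. For $d\le5$, apply Lemma~\ref{lem:tail}. For $d=6$, Chebyshev's inequality and the assumption on $\xi$ bound it by $C\chi(\theta')\xi(\theta')^2r^{-2}\lesssim m^2r^{-2}$.
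\end{proof}

\section{The logarithm}\label{sec:log}
We now show that every dyadic scale contributes $\gtrsim\chi$ to $\EE\|H_U\|_2^2$.

\begin{proof}[Proof of Proposition~\ref{prop:range}]
Write $\chi=\chi(\theta_c-\delta_0)$. We may assume that $\chi$ exceeds any fixed quantity of the form $CA^K$, since otherwise \eqref{eq:lower} gives $\delta_0^{-1}\lesssim1$. By \eqref{eq:lower} and \eqref{eq:hyp}, there is $M\lesssim1$ with $\chi(\theta_c-M\delta_0)\le\chi/2$. Convexity gives $\chi'\ge\chi/(2M\delta_0)\gtrsim\chi^3$. Thus the tree-graph inequality \eqref{eq:tree} is saturated, and \eqref{eq:moments} yields
\begin{equation}\label{eq:saturated}
 \EE\|H_U\|_1\gtrsim\chi^2.
\end{equation}

Let $\gamma$ be the random walk under $\EE$, with vertex set $U$. We use \eqref{eq:H}, with $S=U$, to split $H_U$ into scales. For a walk $\eta$ starting at $u$, let $n(\eta)$ count the neighbours $v$ of $u$ such that $v\notin\eta$ and the edge $uv$ meets $U$. Define
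\[
 h(\eta)=n(\eta)\int_0^\beta w^t(\eta)\,\dd t.
\]
The magnetization in \eqref{eq:H} vanishes when $v\in\eta$, and otherwise lies in $[1,\mu]$. Hence
\begin{equation}\label{eq:branches}
 \sum_{\eta\text{ ending at }z}h(\eta)\le H_U(z)\le\mu\,\Id_U(z)+\mu\sum_{\eta\text{ ending at }z}h(\eta).
\end{equation}
The weight $h(\eta)$ vanishes unless $\eta$ starts within distance one of $U$. By Lemma~\ref{lem:submult},
\begin{equation}\label{eq:h}
 h(\eta)\le Cw(\eta),\qquad h(\eta\circ\eta')\le h(\eta)w(\eta').
\end{equation}

Put $a_j=\EE\sum_{|\eta|=j}h(\eta)$, and let $m\le\sqrt\chi$ be a power of two. Since $\EE|U|\le\chi$ and $\mu\lesssim1$, \eqref{eq:saturated} and \eqref{eq:branches} give $\sum_ja_j\gtrsim\chi^2$. On the other hand, \eqref{eq:h} and \eqref{eq:short} give $\sum_{j\le2m}a_j\lesssim m\chi\le\chi^{3/2}$. Thus $\sum_{j>2m}a_j\gtrsim\chi^2$. Cutting walks after $j$ steps in \eqref{eq:h} shows that $\sum_{i\ge j}a_i\le a_j\chi$. Consequently, $a_j\gtrsim\chi$ for every $j\le2m$. The function
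\[
 H^{(m)}(z)=\sum_{\substack{\eta\text{ ending at }z\\ m<|\eta|\le2m}}h(\eta)
\]
therefore satisfies
\begin{equation}\label{eq:mass}
 \EE\|H^{(m)}\|_1\gtrsim m\chi.
\end{equation}

We next locate most of this mass. Put $r=\lambda m^{3/d}$, with $\lambda\ge1$ to be chosen. Independently of $\gamma$, pick a uniform residue modulo $m$, and \emph{mark} the times $0\le i\le|\gamma|$ in that residue class. We include this choice in $\EE$. Let $B$ be the set of sites within distance $3r$ of $\gamma_i$ for some marked $i$. Then
\begin{equation}\label{eq:volume}
 \EE|B|\le Cr^d\,\frac{\EE[|\gamma|+1]}m\le C\lambda^dm^2\chi.
\end{equation}
Call a time $i$ \emph{bad} if $i<m$, or if $|\gamma_i-\gamma_{i'}|\ge r$ for the last marked time $i'\le i$. For $i\ge m$, the difference $i-i'$ is uniform on $\{0,\dots,m-1\}$. Cutting $\gamma$ at $i'$ and $i$, and applying \eqref{eq:short}, bounds the expected number of bad times by
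\[
 m+\frac{\chi^2}{m\chi}\sum_{|\eta|<m,\ |X(\eta)|\ge r}w(\eta)\lesssim m+\lambda^{-d/3}\chi,
\]
where the walks $\eta$ start at $0$.

If a walk contributing to $H^{(m)}$ ends outside $B$, then either its displacement is at least $r$, or it starts within distance one of $\gamma_i$ for a bad time $i$. By \eqref{eq:h} and \eqref{eq:short},
\[
 \EE\sum_{z\notin B}H^{(m)}(z)\lesssim\chi\,m^2r^{-d/3}+(m+\lambda^{-d/3}\chi)\,m
 \lesssim m\chi\,\big(\lambda^{-d/3}+\chi^{-1/2}\big).
\]
Choose $\lambda\lesssim1$, independently of $m$, so that this is at most half of the lower bound in \eqref{eq:mass}. This is possible because $\chi$ is large. Cauchy--Schwarz and \eqref{eq:volume} now give
\[
 m^2\chi^2\lesssim\Big(\EE\sum_{z\in B}H^{(m)}(z)\Big)^2\le\EE|B|\;\EE\|H^{(m)}\|_2^2\lesssim m^2\chi\,\EE\|H^{(m)}\|_2^2.
\]
Thus $\EE\|H^{(m)}\|_2^2\gtrsim\chi$ for every power of two $m\le\sqrt\chi$.

The functions $H^{(m)}$ are nonnegative, and their sum is at most $H_U$ by \eqref{eq:branches}. The sum rule, in the form \eqref{eq:moments}, gives
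\[
 \chi\ge\EE\|H_U\|_2^2\ge\sum_m\EE\|H^{(m)}\|_2^2\gtrsim\chi\log\chi.
\]
Hence $\log\chi\lesssim1$, and \eqref{eq:lower} gives $\log(1/\delta_0)\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $a=1/(2K)$, with $K$ from Proposition~\ref{prop:range}. If the second upper limit in \eqref{eq:main} were finite, \eqref{eq:hyp} would hold for every small $\delta_0$ with $A=C|\log\delta_0|^a$. The proposition would give $|\log\delta_0|\le C|\log\delta_0|^{1/2}$, which is false for small $\delta_0$. For $d=6$, apply the same argument to $\chi+\xi^2$. Here a bound on $\xi$ for small $\delta$ extends to larger $\delta$, because $\chi\xi^2$ is increasing in $\theta$ and $\chi\ge1$. Finally, if the first upper limit in \eqref{eq:main} were finite, then so would be the second, by \eqref{eq:tauber}.
\end{proof}

\appendix
\section{An explicit temperature range}\label{sec:range}
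We check that $\beta\le1/(14d)$ implies $\theta_c>\pi/4$. In a box $\Lambda$, give every edge the coupling $t\in[0,\beta]$ and every site the field $\theta(t)=\pi/3-\frac{18}5\,d\,t$. At $t=0$, all $\mu_z^\Lambda$ equal $\sqrt3<9/5$. As long as $\theta(t)$ lies below the first zero, \eqref{eq:dJ} and monotonicity give
\[
 \frac{\dd}{\dd t}\mu_z^\Lambda\le2d\Big(\max_v\mu_v^\Lambda-\frac95\Big)\sum_uG^\Lambda(u,z).
\]
Thus every $\mu_z^\Lambda$ remains at most $\sqrt3$. The zeros $\alpha_j$ move continuously, and $\sum_z\mu_z^\Lambda=\sum_j\cot(\alpha_j-\theta(t))$ would diverge if $\theta(t)$ reached the first of them. It therefore never does, and
\[
 \theta_c\ge\theta(\beta)\ge\frac\pi3-\frac9{35}>\frac\pi4.
\]

\end{document}
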